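\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[textwidth=150mm,textheight=220mm,centering]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem*{introremark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}

\title{Catenoidal Assembly for Minimal Immersions\\ of Finite Total Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

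\begin{document}
\maketitle

\begin{abstract}
For $n\geq3$, a closed $n$-manifold is the compactification of a complete minimal submanifold of $\R^N$ with finite total curvature if and only if it immerses in $\R^N$. Every sufficiently large number of ends occurs, and the submanifold can be embedded when $N\geq2n+2$. In particular, every closed $3$-manifold arises from a minimal hypersurface of $\R^4$. We also prove a Runge theorem: every minimal submanifold of Euclidean space of dimension at least three is, on compact sets, a smooth limit of complete ones with finite total curvature. Both results come from cancelling the mean curvature of an arbitrary immersion by the fluxes of many small catenoids.
\end{abstract}

\section{Introduction}

This paper determines which closed manifolds underlie complete minimal submanifolds of finite total curvature. We start from an arbitrary immersion and attach small catenoids to it. Their sizes and axes are the coefficients that have to be matched. Manifolds are smooth and connected, need not be orientable, and have dimension $n\geq3$.

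\paragraph{Prescribing the source.}
Zhang \cite{ZhangAssembly} assembles maps from a common manifold, which may be nonminimal, into a minimal immersion in a round or weighted sphere; see also \cite{ZhangProducts}. In his construction finitely many constants must satisfy a balance equation at every point. His sources therefore carry special structure, such as a transitive group, a Hopf fibration or a Clifford system. This leaves a basic question: which manifolds can be sources when the ambient geometry is fixed in advance? For surfaces in round spheres the question goes back to Lawson \cite{Lawson}.

We answer it for the single weight $W(z)=(1-z_0)^{-n}$ on $\Sn^N$. Stereographic projection turns $W$-weighted area into Euclidean area. The counterparts of closed submanifolds are then the complete minimal immersions $X:\Sigma^n\to\R^N$ of \emph{finite total curvature}, meaning $\int_\Sigma|\II|^n<\infty$.

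By a theorem of Anderson \cite{Anderson} (see also \cite{Moore}), such an immersion is proper and has finitely many ends. Far out, each end is a graph over the exterior of a ball in an $n$-plane, with gradient tending to zero. Cutting each end along a large sphere of that plane and gluing in the ball gives a closed manifold, the \emph{compactification} of $X$.

\begin{thmA}[Matching by catenoids]
Let $f:M^n\to\R^N$ be an immersion of a closed manifold. Suppose $f$ is minimal near a compact set $K$, which may be empty. For every sufficiently large integer $k$, there are a set $P_k\subset M\setminus K$ of $k$ points and a complete minimal immersion
$$X_k:M\setminus P_k\longrightarrow\R^N$$
of finite total curvature whose compactification is $M$.

As $k\to\infty$, we have $X_k\to f$ smoothly near $K$. Moreover, $X_k-f\to0$ in $C^1$ outside disjoint balls about the points of $P_k$ whose total volume tends to zero. If $f$ is an embedding and $N\geq2n+2$, then $X_k$ can be chosen to be a proper embedding.
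\end{thmA}

\paragraph{The topology of finite total curvature.}
With few ends the problem is rigid. One end forces a plane \cite{Anderson}, and a hypersurface with two ends is a catenoid \cite{Schoen}. Further examples are due to Lawlor \cite{Lawlor}, Fakhi and Pacard \cite{FakhiPacard}, Arezzo and Pacard \cite{ArezzoPacard}, and Coutant \cite{Coutant}. They consist topologically of planes joined by necks, so their compactifications are spheres, possibly with one-handles. Once many ends are allowed, minimality imposes no restriction of its own.

\begin{thmB}[Classification of compactifications]
For a closed manifold $M^n$ and $N>n$, the following are equivalent.
\begin{enumerate}
\item[(i)] $M$ admits an immersion into $\R^N$.
\item[(ii)] $M$ is the compactification of a complete minimal immersion into $\R^N$ of finite total curvature.
\item[(iii)] Statement \textup{(ii)} holds with exactly $k$ ends, for every sufficiently large $k$.
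\end{enumerate}
\end{thmB}

Thus all closed $3$-manifolds and all exotic spheres occur already for hypersurfaces; see Corollary \ref{cor:examples}.

\paragraph{Density among all minimal submanifolds.}
For surfaces, L\'opez \cite{Lopez} and Alarc\'on and L\'opez \cite{AlarconLopez} used the Weierstrass representation to approximate compact minimal surfaces by complete ones of finite total curvature. No such representation is available for $n\geq3$. Theorem A gives the corresponding statement in every dimension and codimension.

\begin{thmC}[A Runge theorem]
Let $f:\Sigma^n\to\R^N$ be any minimal immersion and let $D\Subset\Sigma$ be open. There are a closed manifold $M$ containing $D$, finite sets $P_k\subset M\setminus D$, and complete minimal immersions $X_k:M\setminus P_k\to\R^N$ of finite total curvature that converge smoothly to $f$ on $D$. If $f$ is injective and $N\geq2n+2$, they can be chosen to be proper embeddings.
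\end{thmC}

Several ingredients have precedents. Adding a planar end through a small catenoid, together with the linear analysis on the catenoid, is due to Fakhi and Pacard \cite{FakhiPacard}. Balancing a smooth term against the fluxes of many catenoids is the mechanism of doubling constructions, as in Kapouleas and Yang \cite{KapouleasYang}. It also resembles the homogenization of Cioranescu and Murat \cite{CioranescuMurat}. Here the background is an arbitrary immersion, far from minimal, and the fluxes are free controls. This lets us invert the linearized equation locally, without symmetry or nondegeneracy assumptions.

\begin{introremark}
We do not decide whether every closed manifold immerses minimally in a sphere with the constant weight $W=1$. Our proof needs the freedom to move and tilt each end, and that freedom is lost when the ends close up into great spheres. We also make no claim about embedded hypersurfaces or the least number of ends. Anderson's theorem is used only to define compactifications in general and to prove (ii)$\Rightarrow$(i).
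\end{introremark}

In \S~\ref{sec:match} we choose the fluxes and assemble an approximate solution. We correct it to a minimal immersion in \S~\ref{sec:solve}. Embeddedness and Theorems B and C are treated in \S~\ref{sec:appl}. Appendix \ref{app:cat} contains the linear analysis on one catenoid.

\section{A matching principle for catenoidal necks}\label{sec:match}

Fix the H\"older exponent $\alpha=\frac1{12}$. Given a positive scale function $\rho$, we write $|w|_j(y)$ for the $C^{j,\alpha}$ norm of $w$ on the ball of radius $\rho(y)/10$ about $y$, with lengths in the domain measured in units of $\rho(y)$. All sections are regarded as $\R^N$-valued functions.

Let $X$ be an immersion and let $E$ be a subbundle of the trivial bundle with fiber $\R^N$ that is complementary to the tangent bundle. For a section $w$ of $E$, we consider the operator
\begin{equation}\label{eq:op}
w\longmapsto\pi_EH(X+w),
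\end{equation}
where $H$ is the mean curvature vector and $\pi_E$ is orthogonal projection. As long as $X+w$ is an immersion transverse to $E$, it is minimal exactly when \eqref{eq:op} vanishes.

Let $\R^N=T\oplus V$ be an orthogonal splitting with $\dim T=n$. For a map $u$ from a domain in $T$ to $V$, let $\cM(u)$ be the $V$-component of the mean curvature of its graph. Then $\cM(u)=a(Du)D^2u$ with $a$ smooth, and $D\cM(0)=\Delta$. Since $\cM$ is odd, $D^2\cM(0)=0$. With $m(u)=\rho^{-1}|u|_2$, scaling therefore gives
\begin{equation}\label{eq:cubic}
\bigl|D^2\cM(u)[v,w]\bigr|_0\leq C\rho^{-1}m(u)\,m(v)\,m(w)
\end{equation}
whenever $m(u)$ is bounded.

\subsection{The catenoid and its flux}

Let $\omega$ be the area of the unit sphere $\Sn^{n-1}\subset T$ and put $\Phi(x)=\frac{|x|^{2-n}}{(n-2)\omega}$. For a unit vector $e\in V$, the unit catenoid with axis $e$ is parametrized over $\R\times\Sn^{n-1}$ by
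\begin{equation}\label{eq:cat}
(\sigma,\theta)\longmapsto s(\sigma)\theta+z(\sigma)e,\qquad s'^2=1-s^{2-2n},\qquad z'=s^{1-n}.
\end{equation}
Here $s$ is even, strictly increasing for $\sigma>0$, and $s(0)=1$. Since $n\geq3$, the height $z$ is bounded, and we normalize $z(-\infty)=0$. We call $\{\sigma<0\}$ the lower half and $\{\sigma>0\}$ the upper half.

Write a nonzero vector $t\in V$ as $t=\omega r^{n-1}e$, and let $\cC_t$ be the catenoid \eqref{eq:cat} dilated by $r$. We call $t$ its \emph{flux}. Its lower half is the graph of
\begin{equation}\label{eq:flux}
c_t(x)=t\,\Phi(x)+O(|x|^{4-3n}).
\end{equation}
On $\cC_t$ we fix a rotationally symmetric transverse bundle $E$ which contains $V\cap e^\perp$, equals the normal bundle near the waist, and equals $V$ for $|x|\geq2r$. We choose it compatibly with rotations and dilations. Let $J_t$ be the linearization of \eqref{eq:op} at $w=0$. Let $\chi_+$ be a rotationally symmetric cutoff on the upper half, equal to $0$ for $|x|\leq2r$ and to $1$ for $|x|\geq3r$.

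\begin{lemma}[Linear theory on one catenoid]\label{lem:cat}
Let $1\leq|t|\leq\Lambda$ and use the scale $\rho=|x|$. The following hold with constants depending only on $n,N,\Lambda$.
\begin{enumerate}
\item[(a)] There is a linear solution operator $g\mapsto\varphi$ for $J_t\varphi=g$ with this property. Suppose $|g|_0\leq\rho^{-n-1}$ on the lower half and $|g|_0\leq\rho^{-5/2}$ on the upper half. Then $|\varphi|_2\leq C\rho^{2-n}$ on the lower half, and $|\varphi-\chi_+Ax|_2\leq C\rho^{-1/2}$ on the upper half, for a linear map $A:T\to V$ with $|A|\leq C$.
\item[(b)] For $\tau\in V$ there is $Z_\tau\in\ker J_t$, linear in $\tau$, which equals $\tau\Phi+O(\rho^{1-n})$ on the lower end and a constant plus $O(\rho^{2-n})$ on the upper end.
\item[(c)] For linear $A:T\to V\cap t^\perp$ there is $Y_A\in\ker J_t$, linear in $A$, which is $O(\rho^{1-n})$ on the lower end and $Ax+O(\rho^{1-n})$ on the upper end.
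\end{enumerate}
The remainders in \textup{(b)} and \textup{(c)} are measured in $|\cdot|_2$.
\end{lemma}

The proof is in Appendix \ref{app:cat}. The fields $Z_\tau$ change the flux. The fields $Y_A$ tilt the upper end and are needed only for embeddedness.

\subsection{The matching coefficients}

Let $f$ and $K$ be as in Theorem A, and let $H_f$ be the mean curvature of $f$. Choose open sets $K\subset U_0\Subset U_1\Subset U_2\Subset U_3$ such that $\overline U_3$ is disjoint from $\operatorname{supp}H_f$. We take them empty if $K$ is empty. Since $M$ is closed, $\operatorname{supp}H_f\neq\varnothing$.

For small $\eps>0$ we work with $f_\eps=\eps^{-1}f$ and measure distances on $M$ in its induced metric. Its second fundamental form and all derivatives of that form are $O(\eps)$. Its mean curvature is $H_\eps=\eps H_f$. Choose a smooth function $\gamma:M\to[\frac1{n-1},\frac6{n-2}]$ which equals $\frac1{n-1}$ on $\operatorname{supp}H_f$ and $\frac6{n-2}$ on $U_3$. Set
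$$\delta=\eps^{\gamma},\qquad\lambda=\delta^{n-1}.$$
These functions will give the size of a neck and of its flux. On balls of any fixed radius they vary by a factor $1+o(1)$. We have $\delta\geq\eps^6$, and
\begin{equation}\label{eq:scales}
\lambda=\eps\ \text{ on }\operatorname{supp}H_f,\qquad
\lambda=\eps^3\delta^{n/2}\ \text{ on }U_3,\qquad
\delta^{\frac{n-2}{n+1}}\geq\eps^{3/2}\ \text{ on }M.
\end{equation}

Let $\{q_a\}$ be a maximal $1$-separated set in $M$. Let $\{\eta_a\}$ be a partition of unity with $\operatorname{supp}\eta_a\subset B(q_a,2)$ and uniformly bounded derivatives. We call the cell $a$ \emph{active} if $q_a\notin U_1$. The number of active cells lies between $c_1\eps^{-n}$ and $c_2\eps^{-n}$, for positive constants $c_1,c_2$.

Given a large integer $k$, put $\eps=(2c_2/k)^{1/n}$. We can distribute $k$ points $p_i$ among the active balls $B(q_a,\frac14)$ so that each ball receives at least two and at most $\lceil2c_2/c_1\rceil$ of them. We arrange that they are $10d$-separated, with $d\in(0,\frac1{20})$ independent of $\eps$. We write $i\in a$ if $p_i\in B(q_a,\frac14)$. Let $T_i$ and $V_i$ be the tangent and normal spaces at $p_i$, and put $\delta_i=\delta(p_i)$ and $\lambda_i=\lambda(p_i)$.

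\begin{lemma}[Matching]\label{lem:match}
There are vectors $t_i\in V_i$ with $1\leq|t_i|\leq\Lambda$, where $\Lambda$ is independent of $\eps$, such that uniformly over the active cells
\begin{equation}\label{eq:match}
\sum_{i\in a}\lambda_it_i+\int_M\eta_aH_\eps=o\bigl(\lambda(q_a)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:scales}, the vector $\lambda(q_a)^{-1}\int\eta_aH_\eps$ has length at most a constant $C_0$. It differs by $O(\eps)$ from its projection $b_a$ to the normal space at $q_a$. Choose a unit normal $e$ at $q_a$. Put $\tilde t_i=(C_0+2)e$ for all but one $i\in a$, and determine the last vector by $\sum_{i\in a}\tilde t_i=-b_a$. All these vectors are uniformly bounded and have length at least $2$. Their projections $t_i$ to $V_i$ differ from them by $O(\eps)$, and $\lambda_i=(1+o(1))\lambda(q_a)$.
\end{proof}

\subsection{The assembled immersion}

Fix $R_0\geq1$ at least four times the waist radius of every $\cC_t$ with $|t|\leq\Lambda$. Near $p_i$ we place the origin at $f_\eps(p_i)$. Then $f_\eps$ is the graph of a map $u_i:B_i\to V_i$ over $B_i=\{x\in T_i:|x|<3d\}$, with $u_i(0)=0$, $Du_i(0)=0$, and higher derivatives $O(\eps)$.

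Let $\chi$ be a radial cutoff equal to $1$ for $|x|\leq d$ and to $0$ for $|x|\geq2d$. Let $\zeta$ be a cutoff on $M$ at the scale of the necks, equal to $0$ on the balls $\{|x|\leq R_0\delta_i\}$ and to $1$ outside the balls $\{|x|\leq2R_0\delta_i\}$. Put $c_i(x)=\delta_ic_{t_i}(x/\delta_i)$.

We replace the graph of $u_i$ by the catenoid $\delta_i\cC_{t_i}$, with its lower end $\{|x|\geq R_0\delta_i\}$ changed to the graph of
\begin{equation}\label{eq:glue}
\chi c_i+\zeta u_i,\qquad R_0\delta_i\leq|x|<3d.
\end{equation}
The upper end is kept in full. The inserted piece is a cylinder, which we identify radially with $B_i\setminus\{0\}$, keeping the coordinate $x$ on the graph \eqref{eq:glue}. This defines an immersion $X_0$ of $M\setminus P$, where $P=\{p_1,\ldots,p_k\}$. The part $\{|x|\geq R_0\delta_i\}$ of the $i$-th upper end is the $i$-th \emph{leaf}. The complement of the leaves is the \emph{core}.

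We define a transverse bundle $\bar E$ for $f_\eps$. It equals $V_i$ for $|x|\leq2d$, equals the normal bundle outside $\bigcup_iB_i$, and is $O(\eps)$-close to $V_i$, with derivatives, in between. Along $X_0$, let $E$ be the bundle chosen above on the unchanged part of each catenoid, and $\bar E$ elsewhere. Put
$$\cH(w)=\pi_EH(X_0+w),\qquad J=D\cH(0).$$
Let $\bar J$ be the corresponding linearization for $(f_\eps,\bar E)$, and $J_i$ the one for $\delta_i\cC_{t_i}$.

A section $v$ of $\bar E$ gives a section $\zeta v$ of $E$, extended by zero over the necks and leaves. A section $\varphi$ on $\delta_i\cC_{t_i}$ gives a section $\chi\varphi$ of $E$, where $\chi$ is applied only on the lower end. On the annulus $\{d\leq|x|\leq2d\}$ in $B_i$ we put $\psi_i=\Delta(\chi\Phi)$, and we extend it by zero. The divergence theorem gives $\int\psi_i\,dx=1$.

The scale function on $M\setminus P$ is $\rho=|x|$ on the leaves, $\rho=\min\{|x|,d\}$ on the rest of the inserted pieces, and $\rho=d$ elsewhere. For sections over $M$ we use $\rho=\max\{\delta_i,\min\{|x|,d\}\}$ on $B_i$. On the $i$-th inserted piece, $\delta$ and $\lambda$ mean $\delta_i$ and $\lambda_i$. Right-hand sides are measured by
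$$
\|g\|=\sup\frac{|g|_0}{\varpi},\qquad
\varpi=\begin{cases}\lambda+\delta^n\rho^{-n-1}&\text{on the core},\\ \delta^{3/2}\rho^{-5/2}&\text{on the leaves}.\end{cases}
$$
Our unknowns are sections $w$ of $E$ that are asymptotic on each leaf to an affine map $A_ix+b_i$. Their norm is
$$
\|w\|_*=\sup_{\text{core}}\frac{|w|_2}{\delta^{n/2}\rho^{1-n/2}}
+\max_i\left(|A_i|+\frac{|b_i|}{\delta_i}+\sup_{\text{leaf }i}\frac{|w-A_ix-b_i|_2}{\delta^{3/2}\rho^{-1/2}}\right).
$$
We write $o(\varpi)$ for a term whose norm $\|\cdot\|$ tends to zero with $\eps$, uniformly in all the data.

\begin{lemma}[Comparison with the two models]\label{lem:compare}
\leavevmode
\begin{enumerate}
\item[(a)] If $v$ is a section of $\bar E$ with $|v|_2\leq\delta^{n/2}$, then $\|\zeta v\|_*+\|J(\zeta v)-\zeta\bar Jv\|\leq C$.
\item[(b)] If $\varphi$ is a section on $\delta_i\cC_{t_i}$ with $|\varphi|_2\leq\lambda\rho^{2-n}$ on the lower end, then
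$$J(\chi\varphi)=\chi J_i\varphi+[\Delta,\chi]\varphi+o(\varpi).$$
\item[(c)] $\cH(0)=\zeta\,\pi_{\bar E}H_\eps+\sum_i\lambda_it_i\psi_i+o(\varpi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound on $\|\zeta v\|_*$ follows from $\rho\leq1$ on the core. All the other errors are supported on the graphs \eqref{eq:glue}, in the region $|x|\leq2d$, where the operator is $\cM$. There we put $m_1=(\delta/\rho)^{n-1}$ and $m_2=\eps\rho$. We have $m(c_i),m(\chi c_i)\leq Cm_1$ and $m(u_i),m(\zeta u_i)\leq Cm_2$.

The difference between \eqref{eq:glue} and $u_i$ has $m\leq Cm_1$, and $\zeta$ is nonconstant only where $\rho$ is comparable to $\delta$. Hence
$$|J(\zeta v)-\zeta\bar Jv|_0\leq Cm_1\rho^{-2}|v|_2\leq C\varpi\,\delta^{-1}|v|_2.$$
This proves (a).

For (b) and (c), we claim that
\begin{equation}\label{eq:cross}
\rho^{-1}m_1m_2(m_1+m_2)=\eps(\delta/\rho)^{2n-2}+\eps^2\lambda\rho^{2-n}\leq C\eps^{1/2}\varpi .
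\end{equation}
The first summand is at most $C\eps\delta\varpi$, because $2n-2\geq n+1$. For the second, \eqref{eq:scales} gives
$$\varpi=\lambda(1+\delta\rho^{-n-1})\geq\lambda(\delta\rho^{-n-1})^{\frac{n-2}{n+1}}\geq\eps^{3/2}\lambda\rho^{2-n}.$$

In (b) we have $m(\varphi)\leq m_1$. For $|x|\leq d$, the operators $J$ and $J_i$ are the linearizations of $\cM$ at $c_i+\zeta u_i$ and at $c_i$. Thus \eqref{eq:cubic} and \eqref{eq:cross} give $(J-J_i)\varphi=o(\varpi)$. For $d\leq|x|\leq2d$, both operators are $\Delta+o(1)$ and $|\varphi|_2\leq C\lambda$. This proves (b).

The same two inequalities give
$$\cM(\chi c_i+\zeta u_i)=\cM(\chi c_i)+\cM(\zeta u_i)+o(\varpi).$$
The first term vanishes for $|x|\leq d$, and by \eqref{eq:flux} it equals $\lambda_it_i\psi_i+O(\lambda_i^3)$ on the annulus. The second differs from $\zeta\cM(u_i)=\zeta\pi_{\bar E}H_\eps$ by $O(\eps)$, and only where $\varpi$ is comparable to $\delta^{-1}$. This proves (c).
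\end{proof}

\section{From matched data to minimal immersions}\label{sec:solve}

The error $\cH(0)$ is not small in $\|\cdot\|$. Matching says only that it is a sum of cell contributions with almost vanishing integrals. We show that such a sum is removed, up to a small error, by a small perturbation. A general right-hand side is reduced to this case by changing the fluxes.

We use an auxiliary length $L\geq10$. Constants $C$ are independent of $L$ and $\eps$, provided $\eps$ is small in terms of $L$. Constants $C_L$ may depend on $L$. The symbol $o(1)$ refers to $\eps\to0$ with $L$ fixed.

\subsection{Balanced cells}

\begin{lemma}[Removing balanced sources]\label{lem:cell}
Let $0\leq\mu\leq1$. For each active cell, let $h_a$ be a section of $\bar E$ supported in $B(q_a,3)$, with $|h_a|_0\leq\lambda$ and $|\int h_a|\leq\mu\lambda(q_a)$. There is a section $w$ of $E$, depending linearly on $(h_a)$, such that
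$$\|w\|_*=o(1),\qquad\Bigl\|Jw-\zeta\sum_ah_a\Bigr\|\leq C\Bigl(\mu+\frac1L\Bigr)+o(1).$$
\end{lemma}

\begin{proof}
On $B(q_a,4L)$ we use graph coordinates $x$ over the tangent space at $q_a$. We identify $\bar E$ with the normal space at $q_a$ by orthogonal projection. The coefficients of $\bar J-\Delta$ are then bounded in $C^1$ by $C_L\eps$.

Subtract from $h_a$ a vector multiple of a fixed bump function, of size $(C\mu+o(1))\lambda$, to obtain $h_a'$ with $\int h_a'\,dx=0$. Put $v_a'=-\Phi*h_a'$, so that $\Delta v_a'=h_a'$. Then $|v_a'|\leq C\lambda$, and the vanishing integral gives
$$|D^jv_a'|\leq C_j\lambda|x|^{1-n-j}\qquad\text{for }|x|\geq8.$$
Schauder estimates at scale $\rho$ give $|v_a'|_2\leq C\lambda$. At unit scale, the $C^{0,\alpha}$ norm of $h_a'$ is at most $C\lambda\delta^{-\alpha}\leq C\lambda\eps^{-1/2}$. Hence the $C^{2,\alpha}$ norm of $v_a'$ at unit scale has the same bound.

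Cut off $v_a'$ between $|x|=L$ and $|x|=2L$, and call the result $v_a$. The cutoff error is at most $C\lambda L^{-n-1}$. Replacing $\Delta$ by $\bar J$ costs at most $C_L\eps^{1/2}\lambda$. Each point of $M$ lies in the supports of at most $CL^n$ of the $v_a$ and at most $C$ of the $h_a$. Therefore $v=\sum_av_a$ satisfies
$$|v|_2\leq C_L\lambda,\qquad\Bigl|\bar Jv-\sum_ah_a\Bigr|_0\leq\Bigl(C\mu+\frac CL+o(1)\Bigr)\lambda .$$
Since $n\geq3$, we have $\lambda=o(\delta^{n/2})$. Lemma \ref{lem:compare}(a) now shows that $w=\zeta v$ has the stated properties.
\end{proof}

\begin{corollary}[The first correction]\label{cor:first}
There is a section $w_0$ with $\|w_0\|_*=o(1)$ and $\|\cH(0)+Jw_0\|\leq C/L+o(1)$.
\end{corollary}

\begin{proof}
Put $h_a=-\eta_a\pi_{\bar E}H_\eps-\sum_{i\in a}\lambda_it_i\psi_i$. This vanishes for inactive cells. By \eqref{eq:scales} and \eqref{eq:match}, we have $|h_a|_0\leq C\lambda$ and $\int h_a=o(\lambda(q_a))$. Apply Lemmas \ref{lem:cell} and \ref{lem:compare}(c).
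\end{proof}

\subsection{An approximate inverse}

\begin{proposition}[Inversion with free fluxes]\label{prop:inverse}
There is a linear operator $G$ such that
$$\|Gg\|_*\leq C\|g\|,\qquad\|JGg-g\|\leq\Bigl(\frac CL+o(1)\Bigr)\|g\|.$$
\end{proposition}

\begin{proof}
Let $\|g\|\leq1$. Every choice below is linear in $g$.

\emph{Step 1: the necks and leaves.}
Put $\rho_i=\delta_i^{1/(n+1)}$, the radius at which the two terms of $\varpi$ on the core agree. Let $g_i$ be the restriction of $g$ to the $i$-th inserted piece, cut off on the lower end between $|x|=\rho_i$ and $|x|=2\rho_i$. Up to a constant, the rescaled section $\delta_ig_i(\delta_i\,\cdot)$ satisfies the hypothesis of Lemma \ref{lem:cat}(a). Scaling back, we obtain $\varphi_i$ with $J_i\varphi_i=g_i$ and $|\varphi_i|_2\leq C\lambda\rho^{2-n}$ on the lower half.

Put $w_1=\sum_i\chi\varphi_i$. Since $(\delta/\rho)^{n-2}\leq C(\delta/\rho)^{(n-2)/2}$, Lemma \ref{lem:cat}(a) gives $\|w_1\|_*\leq C$. By Lemma \ref{lem:compare}(b),
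$$Jw_1=g-h+o(\varpi),\qquad h=g-\sum_ig_i-\sum_i[\Delta,\chi]\varphi_i.$$
The section $h$ is supported in the part of the core where $\zeta=1$ and $\varpi\leq2\lambda$. We regard it as a section of $\bar E$ over $M$, with $|h|_0\leq C\lambda$.

\emph{Step 2: the region without necks.}
Choose cutoffs $\xi,\xi'$ on $M$, independent of $\eps$. We require that $\xi=1$ near $\overline U_1$ with support in $U_2$, and that $\xi'=1$ near $\overline U_2$ with support in $U_3$. If $K$ is empty, both are zero and this step is void.

Let $\cJ v=\Delta^\perp v+\sum_{j,l}\langle\II_{jl},v\rangle\II_{jl}$ act on normal sections of $f$. It is elliptic and self-adjoint on the closed manifold $M$. Take a nonzero smooth function $\vartheta\geq0$ supported outside $\overline U_3$. By unique continuation \cite{Aronszajn}, no nonzero element of $\ker\cJ$ vanishes on an open set. Thus $\int\vartheta|\cdot|^2$ is positive definite on $\ker\cJ$, and any right-hand side can be made orthogonal to $\ker\cJ$ by adding an element of $\vartheta\ker\cJ$. With the $W^{2,p}$ estimate, this gives a bounded linear map $S:L^\infty\to C^{1,\alpha}$ such that $\cJ Sb=b$ on $U_3$. These norms refer to the metric of $f$, so $S$ does not depend on $\eps$.

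Since $f$ is minimal on $U_3$, we have $\bar Jv=\eps^2\pi_{\bar E}\cJ(v^\perp)$ there. Let $b$ be the normal section with $\pi_{\bar E}b=\xi h$. Let $v$ be the section of $\bar E$ with normal part $\eps^{-2}\xi'Sb$. Recall that $\lambda$ is constant on $U_3$. We obtain
$$\bar Jv=\xi h+h',\qquad h'=\pi_{\bar E}[\cJ,\xi']Sb,\qquad|h'|_0\leq C\lambda .$$
Schauder estimates at scale $\rho$ and \eqref{eq:scales} give $|v|_2\leq C\eps^{-2}\lambda=C\eps\,\delta^{n/2}$. By Lemma \ref{lem:compare}(a), the section $w_2=\zeta v$ satisfies $\|w_2\|_*\leq C\eps$ and
$$Jw_2=h-\zeta h''+o(\varpi),\qquad h''=(1-\xi)h-h'.$$
Here $|h''|_0\leq C\lambda$, and $h''$ vanishes on a fixed neighborhood of $\overline U_1$. In particular, $\eta_ah''=0$ for every inactive cell.

\emph{Step 3: adjusting the fluxes.}
In each active cell choose one index $i=i(a)$, and put
$$\tau_a=\lambda_i^{-1}\pi_{V_i}\int_M\eta_ah'',\qquad w_3=\sum_a\chi\,\delta_iZ_{\tau_a}(\cdot/\delta_i).$$
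Then $|\tau_a|\leq C$, so $\|w_3\|_*\leq C$. On the annulus $d\leq|x|\leq2d$ of the lower end, we have $\delta_iZ_{\tau_a}(x/\delta_i)=\lambda_i\tau_a\Phi+O(\delta_i\lambda_i)$. Lemma \ref{lem:compare}(b) therefore gives
$$Jw_3=\sum_a\lambda_i\tau_a\psi_i+o(\varpi).$$
The remainders $h_a=\eta_ah''-\lambda_i\tau_a\psi_i$ satisfy $|h_a|_0\leq C\lambda$. Their integrals are $O(\eps\lambda_i)$, because $\bar E$ is $O(\eps)$-close to $V_i$ on the cell. Lemma \ref{lem:cell} provides $w_4$ with $\|w_4\|_*=o(1)$ and
$$\|J(w_3+w_4)-\zeta h''\|\leq C/L+o(1).$$
We set $Gg=w_1+w_2+w_3+w_4$.
\end{proof}

\subsection{The nonlinear equation}

\begin{lemma}[Quadratic estimate]\label{lem:quad}
There is $c>0$, independent of $\eps$, such that $X_0+w$ is an immersion transverse to $E$ whenever $\|w\|_*<c$. On this ball, $\cH$ is smooth from $\|\cdot\|_*$ to $\|\cdot\|$, and
$$\|D^2\cH(w)[w',w'']\|\leq C\|w'\|_*\|w''\|_* .$$
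\end{lemma}

\begin{proof}
On the core, $X_0$ and $E$ have uniformly bounded geometry at scale $\rho$ and are uniformly transverse. Also $\rho^{-1}|w|_2\leq(\delta/\rho)^{n/2}\|w\|_*\leq C\|w\|_*$. Rescaling by $\rho$ gives
$$|D^2\cH(w)[w',w'']|_0\leq C\rho^{-3}|w'|_2|w''|_2\leq C\delta^n\rho^{-n-1}\|w'\|_*\|w''\|_*.$$
On a leaf, $\cH(w)=a(Du)D^2u$, where $u$ is the sum of $w$ and the graph function of the catenoid. There $|Dw|_0\leq C\|w\|_*$ and $|D^2w|_0\leq C\varpi\|w\|_*$. The graph function of the catenoid has bounded gradient, and its Hessian is $O(\delta^{n-1}\rho^{-n})=O(\varpi)$. Every derivative of $a(Du)D^2u$ with respect to $u$ is a sum of terms containing exactly one Hessian. This gives smoothness and the estimate.
\end{proof}

Let $\cA$ be the space of tuples $A=(A_i)$ of linear maps $A_i:T_i\to V_i\cap t_i^\perp$, with the maximum norm. It is zero for hypersurfaces. Put $Y(A)=\sum_i\chi\,\delta_iY_{A_i}(\cdot/\delta_i)$. The summands have size $O(\delta_i\lambda_i|A|)$ on the annuli where $\chi$ varies. Lemmas \ref{lem:cat}(c) and \ref{lem:compare}(b) thus give
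\begin{equation}\label{eq:Y}
\|Y(A)\|_*\leq C|A|,\qquad\|JY(A)\|\leq o(1)|A|.
\end{equation}

\begin{proposition}[Exact solutions]\label{prop:exact}
Let $\kappa>0$ be small, and let $\eps$ be small in terms of $\kappa$. There is a smooth family of sections $w_A$, for $A\in\cA$ with $|A|<\kappa$, such that $X_A=X_0+w_A$ is a minimal immersion and
$$\|w_A\|_*\leq C\kappa,\qquad\|\partial_Aw_A[\dot A]-Y(\dot A)\|_*\leq C\kappa|\dot A|.$$
\end{proposition}

\begin{proof}
Choose $L$ and then $\eps$ so that all the quantities $C/L+o(1)$ and $o(1)$ in Corollary \ref{cor:first}, Proposition \ref{prop:inverse} and \eqref{eq:Y} are at most $\kappa^2$. For $\|g\|\leq\kappa$, put $w=w_0+Y(A)+Gg$, so that $\|w\|_*\leq C\kappa$. Write $\cH(w)=\cH(0)+Jw+Q(w)$ and define
$$F(g,A)=g-\cH(w)=(g-JGg)-(\cH(0)+Jw_0)-JY(A)-Q(w).$$
By Lemma \ref{lem:quad}, we have $\|F\|\leq C\kappa^2$, and both partial derivatives of $F$ have norm at most $C\kappa$. For small $\kappa$, the map $F(\cdot,A)$ is a contraction of the closed ball of radius $\kappa$ into its interior. Its fixed point $g_A$ depends smoothly on $A$, with $\|\partial_Ag_A\|\leq C\kappa$. The corresponding section $w_A$ satisfies $\cH(w_A)=0$. It is smooth by elliptic regularity.
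\end{proof}

\begin{proof}[Proof of Theorem A for immersions]
Fix a small $\kappa$, take any $|A|<\kappa$, and set $X_k=\eps X_A$. Each of the $k$ leaves of $X_A$ is a graph over the exterior of a ball in $T_i$, with bounded gradient and with Hessian $O(|x|^{-5/2})$. Hence $X_k$ is proper and complete, and it has finite total curvature.

Cut the $i$-th leaf along a large sphere of $T_i$ and glue in a ball. The inserted cylinder has the same angular coordinate $\theta$ at both ends, so this restores $B_i$. Tilting $T_i$ to the nearby asymptotic plane changes the attaching map only by an isotopy. The compactification is therefore $M$.

Outside the balls $\{|x|\leq\delta_i^{1/2}\}$, we have $X_A-f_\eps=\sum_i\chi c_i+w_A$. This difference is $O(\delta)$, and its gradient is $O((\delta/\rho)^{n/2})=o(1)$. In the metric of $f$, the excluded balls have total volume at most $Ck\eps^n\max_i\delta_i^{n/2}=o(1)$.

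Finally, $U_0$ contains no necks, and there $|w_A|_2\leq C\delta^{n/2}\leq C\eps^3$. Thus $X_k-f=\eps w_A$ has $C^{2,\alpha}$ norm $O(\eps^{2-\alpha})$ on $U_0$ in the metric of $f$. Both immersions are minimal there, so interior elliptic estimates give smooth convergence near $K$.
\end{proof}

\section{Embeddings, topology and density}\label{sec:appl}

We first use the tilts $A$ to put the leaves in general position. Theorems B and C then follow from Theorem A and immersion theory.

\subsection{Separating the leaves}

The next proposition is the remaining assertion of Theorem A, since an injective proper immersion is an embedding.

\begin{proposition}[Generic injectivity]\label{prop:embed}
Suppose $f$ is an embedding and $N\geq2n+2$. If $\kappa$ and then $\eps$ are small, $X_A$ is injective for almost every $A$ with $|A|<\kappa$.
\end{proposition}

\begin{proof}
We fix a large constant $R>R_0$ before choosing $\kappa$.

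\emph{Step 1: the truncated manifold.}
Let $S_R$ be the union of the core and the parts $\{|x|\leq R\delta_i\}$ of the leaves, with its length metric. There is $c_R>0$, independent of $\eps$, such that
\begin{equation}\label{eq:chord}
|X_0(y)-X_0(y')|\geq c_R\operatorname{dist}(y,y')\qquad\text{on }S_R.
\end{equation}
Indeed, an inequality of this form holds uniformly for $f_\eps$. It also holds for a catenoid whose upper end is truncated, and it survives the $C^1$-small change \eqref{eq:glue}. The second fact covers pairs in one inserted piece. The first covers pairs in which neither point lies over a ball $\{|x|\leq2d\}$. For all other pairs, the projections to $M$ are at least $d/2$ apart, while $X_0$ differs by $o(1)$ from $f_\eps$ composed with this projection.

Since $|\nabla w_A|\leq C\kappa$, the map $X_A$ satisfies \eqref{eq:chord} with $c_R/2$ when $\kappa$ is small. In particular, it is injective on $S_R$.

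\emph{Step 2: the position of a double point.}
Define $\ell=|x|$ on the leaves and $\ell=\delta$ on the core. Every section satisfies $|w|\leq C\ell\|w\|_*$.

Suppose $X_A(y)=X_A(y')$ with $y\neq y'$. We can order the points so that $y$ lies on a leaf $i$, at a position $x$ with
$$|x|>R\delta_i,\qquad\ell(y')\leq2|x|.$$
If neither point is in $S_R$, take $y$ to be the one with larger $\ell$. Otherwise, by Step 1, exactly one of them lies in $S_R$, and we call it $y'$. Then $\ell(y')\leq R\delta(y')$, which suffices if $|x|\geq1$. If $|x|<1$, then \eqref{eq:chord} places $y'$ at bounded distance from the $i$-th neck. Hence $\delta(y')\leq2\delta_i$, which again suffices. In all cases $y'$ is not on the $i$-th leaf, because that leaf is a graph.

\emph{Step 3: transversality.}
Put $\Psi(A,y,y')=X_A(y)-X_A(y')$. For $b\in V_i\cap t_i^\perp$, define $\dot A$ by $\dot A_i=|x|^{-2}\langle x,\cdot\rangle\,b$ and $\dot A_j=0$ for $j\neq i$. Then $|\dot A|=|b|/|x|$. By Lemma \ref{lem:cat}(c), we have $Y(\dot A)(y)=b+O(|b|/R)$ and $Y(\dot A)(y')=O(|b|/R)$. Proposition \ref{prop:exact} and Step 2 give
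$$|\partial_A\Psi[\dot A]-b|\leq C(\kappa+R^{-1})|b|.$$
The derivative of $\Psi$ in $y$ differs from the inclusion of $T_i$ by at most $C(\kappa+R^{-1})$.

Let $\Pi_i$ be the orthogonal projection of $\R^N$ onto $t_i^\perp=T_i\oplus(V_i\cap t_i^\perp)$. For large $R$ and small $\kappa$, we have shown that $\Pi_i\Psi$ is a submersion at $(A,y,y')$. The regular zeros of $\Pi_i\Psi$ form a $C^1$ manifold of dimension
$$\dim\cA+2n-(N-1)<\dim\cA.$$
Its projection to $\cA$ has measure zero. Every $A$ for which $X_A$ has a double point lies in one of these $k$ null sets.
\end{proof}

\subsection{The possible compactifications}

\begin{proof}[Proof of Theorem B]
Theorem A with $K=\varnothing$ gives (i)$\Rightarrow$(iii), and (iii)$\Rightarrow$(ii) is immediate.

Assume (ii). Far out on each end, cut off the graph function. This gives a proper immersion whose ends are exactly planar. Invert $\R^N$ about a point lying neither on its image nor on any of these planes. Each end becomes a punctured neighborhood of the center of inversion in a round $n$-sphere. Filling the punctures gives a smooth immersion of the compactification into $\R^N$.
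\end{proof}

We use Hirsch's theorem in the following form \cite{Hirsch,EM}. Suppose $N>n$ and there is a fiberwise injective bundle map $TM\to\R^N$. Then $M$ immerses in $\R^N$. If the bundle map is the differential of an immersion near a compact set, the immersion of $M$ can be chosen to agree with it near that set.

\begin{corollary}[Examples]\label{cor:examples}
Among complete minimal submanifolds of finite total curvature, the following occur.
\begin{enumerate}
\item[(a)] Every closed $n$-manifold is the compactification of an embedded one in $\R^{2n+2}$. It is also the compactification of an immersed one in $\R^{2n-b(n)}$, where $b(n)$ is the number of ones in the binary expansion of $n$.
\item[(b)] Every closed $3$-manifold is the compactification of an immersed hypersurface. So is every stably parallelizable closed manifold, and in particular every homotopy sphere.
\item[(c)] For each $n\geq4$, every finitely presented group is the fundamental group of an immersed hypersurface in $\R^{n+1}$.
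\end{enumerate}
\end{corollary}

\begin{proof}
Every closed $n$-manifold embeds in $\R^{2n+2}$ by Whitney's theorem and immerses in $\R^{2n-b(n)}$ by \cite{Cohen}. This gives (a), and also the first assertion of (b), since $b(3)=2$. A stably parallelizable $n$-manifold immerses in $\R^{n+1}$ by Hirsch's theorem, and homotopy spheres are stably parallelizable \cite[Theorem~3.1]{KervaireMilnor}.

For (c), embed a finite $2$-complex with the given fundamental group in $\R^{n+1}$, and let $M$ be the boundary of a smooth regular neighborhood. The complex has codimension at least three, so $M$ has the same fundamental group. Removing finitely many points does not change it.
\end{proof}

\subsection{Approximation of minimal submanifolds}

\begin{proof}[Proof of Theorem C]
Choose a compact connected domain $\Sigma_0\subset\Sigma$ with smooth boundary whose interior contains $\overline D$. Let $M$ be the boundary of $\Sigma_0\times[0,1]$, with the corners rounded. We identify a compact neighborhood $D'$ of $\overline D$ with $D'\times\{1\}\subset M$.

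Let $\nu$ be the pullback to $M$ of the normal bundle of $f$. The outward normal of $M$ in $\Sigma_0\times[0,1]$ and the immersion $f\times\mathrm{id}$ give a trivialization
$$TM\oplus\nu\oplus\R\cong M\times\R^{N+1}.$$
Over $D'$, it restricts to $df$ on $TM$ and sends the unit vector of the last summand to $e_{N+1}$. The image of that unit vector defines a map $M\to\Sn^N$. Since $n<N$, this map is homotopic to the constant $e_{N+1}$ relative to a neighborhood of $\overline D$. Lifting the homotopy to $\mathrm{SO}(N+1)$ gives a fiberwise injective map $TM\to\R^N$ equal to $df$ near $\overline D$.

By Hirsch's theorem, there is an immersion $\tilde f:M\to\R^N$ that agrees with $f$ near $\overline D$. If $f$ is injective and $N\geq2n+2$, a general position perturbation away from $\overline D$ makes $\tilde f$ an embedding. Now apply Theorem A to $\tilde f$ with $K=\overline D$.
\end{proof}

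\appendix

\section{The Jacobi operator of the catenoid}\label{app:cat}

We prove Lemma \ref{lem:cat}. The analysis of the hypersurface direction is standard; compare \cite{FakhiPacard}. By scaling, we may take $r=1$, so that $\rho=s$.

The normal bundle of \eqref{eq:cat} is spanned by $V\cap e^\perp$ and the unit vector $\mathbf n=-s^{1-n}\theta+s'e$. Orthogonal projection identifies it with $E$. On the ends this only multiplies the $e$-component by $s'=\pm1+O(s^{2-2n})$. We may therefore work with the usual Jacobi operator. It acts by the Laplacian $\Delta_\cC$ on $V\cap e^\perp$, and on the coefficient of $\mathbf n$ it acts by
$$\mathcal L=\Delta_\cC+n(n-1)s^{-2n}.$$

Let $\mathcal B$ and $\mathcal B'$ be the Banach spaces of functions with norms $\sup s^{1/2}|\varphi|_2$ and $\sup s^{5/2}|g|_0$. From \eqref{eq:cat} we have $\Delta_\cC s=(n-1)/s$ and $|\nabla s|\leq1$. Hence
$$\Delta_\cC s^{-1/2}\leq-\tfrac12\bigl(n-\tfrac52\bigr)s^{-5/2}.$$
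Using this barrier on an exhaustion, with the maximum principle and Schauder estimates, we see that $\Delta_\cC:\mathcal B\to\mathcal B'$ is an isomorphism. The potential is a compact perturbation, so $\mathcal L:\mathcal B\to\mathcal B'$ is Fredholm of index zero.

To find its kernel, let $a(\sigma)$ be the coefficient of a spherical harmonic of degree $l$ in a decaying solution.
\begin{itemize}
\item For $l=0$, the equation has the two solutions $s'$ and $(z-z(0))s'-s^{2-n}$, coming from axial translation and dilation. One is odd, the other is even, and both have nonzero limits. Hence $a=0$.
\item For $l=1$, translation along $T$ gives the positive solution $s^{1-n}$. Every independent solution grows, so $a$ is a multiple of $s^{1-n}$.
\item For $l\geq2$, a decaying solution is $O(s^{2-n-l})$, so $a/s^{1-n}$ tends to zero at both ends. This quotient satisfies a second-order equation with negative zeroth-order coefficient $(n-1-l(l+n-2))s^{-2}$. The maximum principle gives $a=0$.
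\end{itemize}
The kernel is thus spanned by the $n$ functions $s^{1-n}\theta_j$. They annihilate the range, by integration by parts, and the range has codimension $n$.

The coordinates $x_j=s\theta_j$ are harmonic, so $\mathcal L(\chi_+x_j)=O(s^{1-2n})$ belongs to $\mathcal B'$. Green's formula on the upper end gives
$$\int_\cC\mathcal L(\chi_+x_j)\,s^{1-n}\theta_l=n\int_{\Sn^{n-1}}\theta_j\theta_l ,$$
which is $\omega$ for $j=l$ and zero otherwise. Hence $\mathcal L$ maps $\mathcal B\oplus\operatorname{span}\{\chi_+x_j\}$ onto $\mathcal B'$ with finite-dimensional kernel, and it has a bounded right inverse. Together with $\Delta_\cC^{-1}$, this defines the operator in (a) and proves the estimate on the upper half.

On the lower end we have $|\varphi|_2\leq Cs^{-1/2}$ so far. In graph coordinates, \eqref{eq:cubic} and \eqref{eq:flux} give
$$\Delta\varphi=g+O(s^{-2n-1/2})=O(s^{-n-1}).$$
Cut off $\varphi$ near the neck and regard it as a function on $T$. It tends to zero, so by Liouville's theorem it equals $-\Phi*\Delta\varphi$. This convolution is $O(s^{2-n})$, and Schauder estimates finish the proof of (a).

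For (b), suppose first that $\tau\perp e$. The height $z$ is harmonic, and we take $Z_\tau=\omega^{-1}z\tau$. For $\tau$ parallel to $e$, we take a multiple of the Jacobi field of dilation about the origin. On an end with graph function $u$, that field is $u-Du\cdot x$. It equals $(n-1)t\Phi+O(s^{4-3n})$ on the lower end, and a constant plus $O(s^{2-n})$ on the upper end.

For (c), put
$$\beta(\sigma)=\int_{-\infty}^\sigma s^{-n-1}\Big/\int_{-\infty}^{\infty}s^{-n-1}.$$
Since $s^{n+1}\beta'$ is constant, each function $\beta x_j$ is harmonic. We have $\beta=O(s^{-n})$ on the lower end and $\beta=1+O(s^{-n})$ on the upper end. Thus $Y_A=\beta Ax$ has the required properties. \qed

\end{document}
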